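\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pa}{\partial}
\newcommand{\de}{\delta}
\newcommand{\al}{\alpha}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\La}{\Lambda}
\newcommand{\lag}{\langle}
\newcommand{\rag}{\rangle}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CT}{\mathcal{T}}
\newcommand{\CX}{\mathcal{X}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\su}{\mathsf{u}}
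\newcommand{\fm}{\mathfrak{m}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Undercompressive shocks of the VPB system]{Stable undercompressive shock waves of the Vlasov-Poisson-Boltzmann system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Vlasov-Poisson-Boltzmann system for ions in slab symmetry, with the electron density a given increasing function of the electric potential. The known stability theorems support the principle that solutions approach the classical Riemann solution of the quasineutral Euler equations. We prove that this principle fails when the total pressure is not convex. Near an inflection point of the pressure we construct nonnegative shock profiles that are supersonic on both sides. They produce entropy but violate the admissibility conditions of Lax and Liu, and their end states depend on the ratio of the mean free path to the Debye length. We prove that they are nonlinearly asymptotically stable, with no zero-mass condition and no spectral hypothesis. It follows that the quasineutral hydrodynamic limit can select a nonclassical solution. For two Maxwellian electron populations, such waves occur if and only if the temperature ratio exceeds $5+2\sqrt6$. The proof combines a weighted energy estimate uniform in the spectral parameter, the Miura transformation and the $H$-theorem.
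\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Problem}
A kinetic equation with different equilibria at $x=\pm\infty$ is expected to behave, for large time, like the solution of a Riemann problem. Duan and Liu \cite{DL} confirmed this for rarefaction waves in a collisional plasma, under a hypothesis on the electrons that makes the pressure convex. This paper is about what happens without convexity.

The distribution $F(t,x,\xi)\ge0$ of the ions, $x\in\R$, $\xi\in\R^3$, and the potential $\phi(t,x)$ solve the Vlasov-Poisson-Boltzmann (VPB) system
\begin{equation}\label{VPB}
\left\{\begin{aligned}
&\pa_tF+\xi_1\pa_xF-\pa_x\phi\,\pa_{\xi_1}F=\ve^{-1}Q(F,F),\\
&-\lambda^2\pa_x^2\phi=\rho[F]-\rho_e(\phi),\qquad \rho[F]=\int_{\R^3}F\,d\xi,
\end{aligned}\right.
\end{equation}
where $\ve$ is the mean free path and $\lambda$ the Debye length. We prescribe
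\begin{equation}\label{data}
F|_{t=0}=F_0,\qquad \lim_{x\to\pm\infty}[F,\phi]=[M_\pm,\phi_\pm],\qquad \rho_\pm=\rho_e(\phi_\pm).
\end{equation}
Here $M_\pm=M_{[\rho_\pm,u_\pm,\theta_\pm]}$ and $M_{[\rho,u,\theta]}=\rho(2\pi\theta)^{-3/2}e^{-|\xi-ue_1|^2/2\theta}$. We use the symmetric form of the hard-sphere operator,
\begin{gather*}
Q(f,g)=Q^+(f,g)-\tfrac12\big(f\Upsilon[g]+g\Upsilon[f]\big),\qquad
\Upsilon[f]=\iint_{\R^3\times\mathbb S^2}|(\xi-\xi_*)\cdot\omega|f(\xi_*)\,d\xi_*d\omega,\\
Q^+(f,g)=\frac12\iint_{\R^3\times\mathbb S^2}|(\xi-\xi_*)\cdot\omega|\big(f(\xi')g(\xi'_*)+g(\xi')f(\xi'_*)\big)\,d\xi_*d\omega,
\end{gather*}
with $\xi'=\xi-[(\xi-\xi_*)\cdot\omega]\omega$ and $\xi_*'=\xi+\xi_*-\xi'$. We assume throughout:
\begin{itemize}
\item[$(\CA)$] $\rho_e$ is smooth on an interval containing $0$, $\rho_e>0$, $\rho_e'>0$ and $\rho_e(0)=1$.
\end{itemize}
In \cite{DL} it is also assumed that $\rho_e\rho_e''\le(\rho_e')^2$. This holds for a single Maxwellian population of electrons, but fails for two:
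\begin{equation}\label{twoT}
\rho_e(\phi)=\frac{e^\phi+y_0e^{\zeta\phi}}{1+y_0},\qquad y_0>0,\quad \zeta=\frac{T_{\rm hot}}{T_{\rm cold}}>1 .
\end{equation}
The law \eqref{twoT} is a standard model for laser-produced plasmas \cite{BFL}.

\subsection{Quasineutral Euler equations and undercompressive shocks}
Let $p_e'=\rho_e$. As $\ve,\lambda\to0$, system \eqref{VPB} formally becomes
\begin{equation}\label{Euler}
\left\{\begin{aligned}
&\pa_t\rho+\pa_x(\rho u)=0,\qquad \pa_t(\rho u)+\pa_x(\rho u^2+\CP)=0,\\
&\pa_t\big[\rho(\mathsf e+\tfrac12u^2)\big]+\pa_x\big[\rho u(\mathsf e+\tfrac12u^2)+\CP u\big]=0,
\end{aligned}\right.
\end{equation}
with $\rho=\rho_e(\phi)$, $\CP=\rho\theta+p_e(\phi)$ and $\mathsf e=\frac32\theta+\phi-p_e(\phi)/\rho$. We regard $\CP$ as a function of $v=1/\rho$ and of the entropy $S=\ln(\theta^{3/2}/\rho)$. Then $d\mathsf e=\theta\,dS-\CP\,dv$, and
\begin{equation}\label{Pvv}
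c_s^2:=-v^2\CP_v=\frac53\theta+\frac{\rho}{\rho_e'},\qquad
\CP_{vv}=\frac{40}9\rho^3\theta+\rho^4\,\frac{3(\rho_e')^2-\rho_e\rho_e''}{(\rho_e')^3}.
\end{equation}
The characteristic speeds are $u$ and $u\pm c_s$.

Consider a shock of \eqref{Euler} in its rest frame, with $u_\pm>0$. Lax's condition requires $u_->c_{s-}$ and $u_+<c_{s+}$. For nonconvex pressure, the classical Riemann solution is selected by Liu's condition \cite{Liu}, which implies the non-strict form of these inequalities. For small data this solution is the vanishing viscosity limit \cite{BB}. We call the shock \emph{undercompressive} if
\begin{equation}\label{under}
u_->c_{s-}\quad\text{and}\quad u_+>c_{s+}.
\end{equation}
All characteristics cross such a shock, and it never occurs in a classical Riemann solution.

In place of convexity we assume that the pressure has an inflection point:
\begin{itemize}
\item[$(\CN)$] there is $\theta_0>0$ such that $\CP_{vv}=0<\CP_{vvv}$ at $\rho=1$, $\theta=\theta_0$.
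\end{itemize}
We write $S_0$ for the entropy of this state, and set
\begin{equation}\label{consts}
\kappa=\rho_e'(0),\qquad u_0^2=\tfrac53\theta_0+\kappa^{-1},\quad u_0>0,\qquad A^2=\frac{12}{\kappa^4\CP_{vvv}(1,S_0)} .
\end{equation}
The constant $A$ may have either sign.

\subsection{Macro-micro decomposition}
Let $\mu=M_{[1,u_0,\theta_0]}$, $\lag\xi\rag=(1+|\xi|^2)^{1/2}$ and
\[
\lag f,g\rag=\int_{\R^3}\frac{f\bar g}{\mu}\,d\xi,\qquad |f|_0^2=\lag f,f\rag,\qquad |f|_\pm=\big|\lag\xi\rag^{\pm1/2}f\big|_0 .
\]
The kernel of $L=-2Q(\mu,\cdot)$ is $\mu\,{\rm span}\{1,\xi,|\xi|^2\}$. Let $P$ be the orthogonal projection onto it and $P^\perp=I-P$. We call $f$ \emph{microscopic} if $Pf=0$, that is, if its five moments vanish. Write
\[
Pf=\mu\Big\{\rho[f]+\frac{\su\cdot(\xi-u_0e_1)}{\theta_0}+\vartheta\,\frac{|\xi-u_0e_1|^2-3\theta_0}{2\theta_0^2}\Big\}
\]
and $\pi_f^2=\theta_0|\rho[f]|^2+3|\vartheta|^2/(2\theta_0)$. Then
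\[
\mathcal F(f):=\theta_0\lag\xi_1Pf,Pf\rag=u_0(\pi_f^2+|\su|^2)+2\re\,\bar\su_1(\theta_0\rho[f]+\vartheta).
\]
Since $|\theta_0\rho[f]+\vartheta|^2\le\frac53\theta_0\pi_f^2$ and $u_0^2-\frac53\theta_0=1/\kappa$, we get
\begin{equation}\label{super}
\mathcal F(f)\ge c|Pf|_0^2,\qquad \mathcal F(f)\ge\frac{|\su_1|^2}{\kappa u_0}.
\end{equation}
Thus the flow is strictly supersonic for the ions alone.

\subsection{The main result}
For a weight $\varpi(x)$ put
\[
\|f\|^2_{H^k(\varpi)}=\sum_{i+|\beta|\le k}\int_\R\varpi^2\,|\pa_x^i\pa_\xi^\beta f|_0^2\,dx .
\]
The norms $H^k_\pm(\varpi)$ use $|\cdot|_\pm$ instead of $|\cdot|_0$. We omit $\varpi$ when $\varpi=1$.

\begin{theorem}\label{main}
Assume $(\CA)$ and $(\CN)$. There is a constant $\Gamma>0$, given in \eqref{Gamma}, with the following property. For each $\nu\in(0,2)$ and either sign of $A$ there is $\de_0>0$ such that the statements below hold whenever
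\begin{equation}\label{scaling}
0<\de<\de_0,\qquad \lambda=\de,\qquad \ve=\Gamma\nu\de^2 .
\end{equation}

\noindent{\rm(i) Existence.} System \eqref{VPB} has a stationary solution $[F^s,\phi^s]$ with $F^s\ge0$ and
\[
\phi^s(x)=A\de\Big(\tanh x-\frac\nu6\Big)+O(\de^2).
\]
It converges like $e^{-|x|}$ to quasineutral states $[M_\pm,\phi_\pm]$ as $x\to\pm\infty$. These states form an undercompressive shock of \eqref{Euler} with speed zero, and $S_+>S_-$.

\smallskip
\noindent{\rm(ii) Stability.} Let $\al=(2-\nu)/8$. There are $\eta_0,\sigma,C>0$, depending on $\de$ and $\nu$, such that if
\[
F_0\ge0,\qquad E_0:=\|F_0-F^s\|_{H^1(\cosh\al x)}\le\eta_0,
\]
then \eqref{VPB}, \eqref{data} has a unique global solution $F\ge0$ with $F-F^s\in C([0,\infty);H^1)\cap L^2_{\rm loc}([0,\infty);H^1_+)$. There is $X_\infty$ with $|X_\infty|\le CE_0$ such that $\widetilde F=F-F^s(\cdot-X_\infty)$ and $\widetilde\phi=\phi-\phi^s(\cdot-X_\infty)$ satisfy
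\begin{gather}
\|\widetilde F(t)\|_{H^1}\le CE_0^{1/3},\qquad \|\widetilde F(t)\|_{H^1(e^{-\al x})}\le CE_0e^{-\sigma t},\label{bounds}\\
\lim_{t\to\infty}\sup_{x\in\R}\Big\{\int_{\R^3}\lag\xi\rag^2|\widetilde F(t,x,\xi)|\,d\xi+|\widetilde\phi(t,x)|\Big\}=0 .\label{limit}
\end{gather}
\end{theorem}

Rescaling $(t,x)$ multiplies $\ve$ and $\lambda$ by the same factor. So \eqref{scaling} only fixes the ratio $\ve/\lambda=\Gamma\nu\de$, and the theorem applies to every sufficiently small ratio. The system of \cite{DL}, where $\ve=\lambda=1$, is reached by also rescaling $\xi$ and $\phi$.

For $A<0$ the density decreases across the wave, which is then a \emph{rarefaction shock}. For both signs the end states obey the kinetic relation
\begin{equation}\label{kin}
\phi_++\phi_-=-\frac{A}{3\Gamma}\,\frac\ve\lambda+O(\de^2).
\end{equation}
It involves a ratio that does not appear in \eqref{Euler}.

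\begin{corollary}\label{cor1}
Let $F$ be any solution in Theorem \ref{main}{\rm(ii)}. Then $F^\tau(t,x,\xi)=F(t/\tau,x/\tau,\xi)$ solves the VPB system with parameters $(\tau\ve,\tau\lambda)$, and
\[
\sup_{t\ge0}\big\|F^\tau(t)-M_-\mathbf 1_{x<0}-M_+\mathbf 1_{x>0}\big\|_{L^2}\le C\tau^{1/2}.
\]
The limit as $\tau\to0$ is a weak solution of \eqref{Euler} that satisfies the entropy inequality. It is not the classical solution of its Riemann problem.
\end{corollary}

\begin{corollary}\label{cor2}
If $\rho_e\rho_e''\le3(\rho_e')^2$ everywhere, then \eqref{Euler} has no undercompressive shock. For the law \eqref{twoT}, this is the case when $\zeta\le5+2\sqrt6$. When $\zeta>5+2\sqrt6$, condition $(\CN)$ holds for a nonempty open set of $y_0$, and Theorem \ref{main} applies.
\end{corollary}

\begin{remark}
The waves are weak and the perturbations are small and planar. We do not treat far-field states off the kinetic relation, for which further waves would appear.
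\end{remark}

\subsection{Literature}
Weak shock profiles of the Boltzmann equation were constructed by Caflisch and Nicolaenko \cite{CN}. Their positivity and stability are due to Liu and Yu \cite{LY} and Yu \cite{Yu}. Rarefaction waves were treated by Liu, Yang, Yu and Zhao \cite{LYYZ}, and the hydrodynamic limit to generic Riemann solutions recently by Choe, Kang and Kim \cite{CKK}. For plasmas, besides \cite{DL}, we mention the wave patterns of the bipolar VPB system \cite{LWYZ} and the rarefaction waves of the Vlasov-Poisson-Landau system \cite{DYY}.

At the fluid level, ion-acoustic shocks of the Navier-Stokes-Poisson system were studied in \cite{DLZ}. Recent preprints treat the heat-conducting system \cite{DLi,LiY} and its generic Riemann solutions \cite{BSX}. In all these works the waves are classical.

Undercompressive shocks are known from the theory of diffusive-dispersive regularizations; see LeFloch \cite{Le}. The model case is the modified KdV-Burgers equation. Its undercompressive profiles were found by Jacobs, McKinney and Shearer \cite{JMS}, and their stability was studied by Dodd \cite{Do} and by Howard and Zumbrun \cite{HZ}. The profile $\tanh x$ and the leading term of \eqref{kin} are those of \cite{JMS}.

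In plasma physics, the threshold $5+2\sqrt6$ was found by Bezzerides, Forslund and Lindman \cite{BFL}, who predicted rarefaction shocks above it. The related dissipationless fronts are known as ion-acoustic double layers \cite{BS}. To our knowledge, no undercompressive shock has previously been constructed, or shown to be stable, for a kinetic equation with the Boltzmann collision operator.

\subsection{Key points of the proof}
\begin{itemize}
\item The profile is a perturbation of an isentropic Bernoulli flow. Its potential solves the equation of \cite{JMS} to leading order. The kinetic correction is found with a penalization borrowed from Ukai, Yang and Yu \cite{UYY}.
\item By \eqref{under}, disturbances leave the shock downstream, so they decay in the weight $e^{-\al x}$. We combine a weighted and an unweighted norm, as Pego and Weinstein did for solitons \cite{PW}.
\item The main step is Proposition \ref{res}. The slow mode is damped at the rate $\de^2$, while the coefficients vary by $O(\de)$. We subtract the steady response of the ions to the potential, which removes the terms of order $\de$ from the energy identity for all values of the spectral parameter at once. The conservation laws then give a scalar equation. We treat it by the Miura transformation, whose use in stability problems goes back to Merle and Vega \cite{MV}.
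\item The unweighted norm is controlled by the $H$-theorem behind a slowly moving cutoff. Derivatives are recovered by a damping estimate of the type used in \cite{MZ}, built on the functional of Mouhot and Neumann \cite{MN}.
\end{itemize}

Section 2 constructs the profile and Section 3 contains the a priori estimates. Section 4 gives local existence, and Section 5 completes the proof. The appendix collects the collision inequalities and two deferred proofs.

\smallskip
\noindent{\it Notations.} We fix $\nu$ and $A$, assume \eqref{scaling}, and take $\de$ small. The constants $c,C$ and the symbol $O(\cdot)$ are independent of $\de$, while $c_\de,C_\de$ may depend on it. A prime denotes $\pa_x$ on functions of $x$. The notation $H^k(\varpi)$ is also used for functions of $x$ alone, and then $k$ may be negative. Integrations by parts for solutions of transport equations are justified by cutoffs and Friedrichs' mollifier lemma.

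\section{Undercompressive shock profiles}

\subsection{Steady Euler flows}
For $|J|\le1$ define $\phi_-$ and $j>0$ by
\[
\phi_-=-A\de\Big(1+\frac\nu6\Big),\qquad j^2=u_0^2+\frac{\de^2}{\kappa^2}\Big(J-2-\frac{\nu^2}6\Big).
\]
For $(\phi,S)$ near $(0,S_0)$, let $\CM(\phi,S)=M_{[R,U,\Theta]}$ be the Maxwellian near $\mu$ with
\begin{equation}\label{Bern}
RU=j,\qquad \tfrac12U^2+\tfrac52\Theta+\phi=B,\qquad \Theta^{3/2}=Re^S .
\end{equation}
The constant $B$ is fixed by $R(\phi_-,S_0)=\rho_e(\phi_-)$. The implicit function theorem applies because $u_0^2>\frac53\theta_0$, and $R_\phi=R/(U^2-\frac53\Theta)$. Put
\[
m=\CM_\phi,\qquad b=\xi_1m-\pa_{\xi_1}\CM,\qquad n=1+\Theta\, m/\CM .
\]
The function $n$ is a combination of $1,\xi_1,|\xi|^2$. The fluxes of mass, momentum and energy of $\CM$ are $j$, $jU+R\Theta$ and $j(B-\phi)$. Differentiating them with the help of \eqref{Bern} gives
\begin{equation}\label{ids}
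\int\xi_1m\,d\xi=0,\qquad Pb=0,\qquad \int\xi_1(1,\xi,|\xi|^2)\CM_S\,d\xi=(0,-R\Theta e_1,0).
\end{equation}
Directly from the definitions,
\begin{equation}\label{xin}
\xi_1n=U+\Theta\, b/\CM .
\end{equation}
We write $m_0,b_0,n_0$ for the values at $\de=0$, $(\phi,S)=(0,S_0)$. Note that $b_0\neq0$, since $b_0/\mu$ has a nonzero cubic term.

Let $W(\phi,S)=\rho_e(\phi)-R(\phi,S)$ and $N(w)=(w^2-1)(2w-\nu)$.

\begin{lemma}\label{cubic}
If $\phi=A\de(w-\nu/6)$ with $w$ bounded, then
\[
W(\phi,S_0)=A\de^3\big\{N(w)+J(w+1)+\de\,\tilde r(w,J,\de)\big\},
\]
where $\tilde r$ is smooth and vanishes at $w=-1$.
\end{lemma}

\begin{proof}
Let $v=1/R(\phi,S_0)$ and $v_-=1/\rho_e(\phi_-)$. By \eqref{Bern},
\[
\phi-\rho_e^{-1}(1/v)=-\int_{v_-}^v y\,\big(j^2+\CP_v(y,S_0)\big)\,dy .
\]
By $(\CN)$, $j^2+\CP_v(y,S_0)=j^2-u_0^2+\frac12\CP_{vvv}(1,S_0)(y-1)^2+O(\de^3)$. The integral is therefore $O(\de^3)$, and $v-1=-\kappa\phi+O(\de^2)$. Hence
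\[
W(\phi,S_0)=\kappa^2(j^2-u_0^2)(\phi-\phi_-)+2A^{-2}(\phi^3-\phi_-^3)+O(\de^4).
\]
Now insert the definitions of $j$ and $\phi_-$. The function $W$ is smooth in $(w,J,\de)$ and vanishes at $w=-1$.
\end{proof}

\subsection{Two linear problems}
By \eqref{super} and \eqref{coer}, for a small fixed $\gamma>0$ the operator $L^\sharp g=Lg+\gamma P(\xi_1g)$ satisfies
\begin{equation}\label{sharp}
\lag L^\sharp g,g\rag\ge c|g|_+^2\qquad\text{for real } g.
\end{equation}
The next lemma is proved in the appendix.

\begin{lemma}\label{steady}
{\rm(a)} There is $g_0(\xi)$ with $Lg_0=-b_0$, $P(\xi_1g_0)=0$ and $|\pa_\xi^\beta g_0|_+<\infty$ for all $\beta$.

{\rm(b)} Let $\phi$ be bounded, $\|\phi'\|_{C^3}\le1$, and $\ve$ small. For each microscopic $h\in H^3_-(\cosh x)$ there is a unique $g\in H^3_+(\cosh x)$ with
\[
\CT g:=\xi_1g'-\phi'P^\perp\pa_{\xi_1}g+\ve^{-1}Lg=h,\qquad P(\xi_1g)=0 .
\]
It satisfies $\|g\|_{H^3_+(\cosh x)}\le C\ve\|h\|_{H^3_-(\cosh x)}$.
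\end{lemma}

We set
\begin{equation}\label{Gamma}
\fm=\lag Lg_0,g_0\rag=-\lag b_0,g_0\rag>0,\qquad \Gamma=\frac{u_0}{\theta_0\fm}.
\end{equation}
Integrating \eqref{xin} against $g_0$ gives $u_0\rho[g_0]=\theta_0\fm$. Thus
\begin{equation}\label{visc}
\ve\rho[g_0]=\nu\de^2,\qquad \theta_0\ve\fm=u_0\nu\de^2 .
\end{equation}

The function $w_0=\tanh x$ solves $w_0''+\nu w_0'=N(w_0)$. The linearization of this equation factorizes:
\begin{equation}\label{fact}
\begin{gathered}
\CL:=-\pa_x^2-\nu\pa_x+N'(w_0)=\widetilde\sD\sD,\\
\sD=\pa_x+2w_0,\qquad \widetilde\sD=-\pa_x+2w_0-\nu,\qquad \sD w_0'=0 .
\end{gathered}
\end{equation}
Let $\CX^k$ be the Hilbert space $H^k(\cosh x)\oplus\R(1+w_0)$. It is an algebra for $k\ge1$.

\begin{lemma}\label{ode}
For each $r\in\CX^3$ there is a unique $(z,J)\in\CX^5\times\R$ with $\CL z+J(1+w_0)=r$ and $z(0)=0$. It satisfies $\|z\|_{\CX^5}+|J|\le C\|r\|_{\CX^3}$.
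\end{lemma}

\begin{proof}
The function $\psi=e^{\nu x}w_0'$ decays exponentially at both ends, because $\nu<2$. The equation $\widetilde\sD q=r-J(1+w_0)$ has a bounded solution exactly when its right side is orthogonal to $\psi$. This determines $J$, and then
\[
q(x)=\frac1{\psi(x)}\int_x^{\pm\infty}\psi\,\big(r-J(1+w_0)\big)\,dy,\qquad z(x)=w_0'(x)\int_0^x\frac q{w_0'}\,dy ,
\]
where we take the sign of $x$ in the first formula. The first integral runs away from the origin and has an exponentially decaying kernel. The second has a kernel bounded by $Ce^{-2|x-y|}$. Since $w_0$ converges at the rate $e^{-2|x|}$, both operators map $\CX^k$ to $\CX^{k+1}$.
\end{proof}

\subsection{Construction of the profile}
\begin{proposition}\label{profile}
System \eqref{VPB} has a stationary solution
\[
F^s=\CM(\phi^s,S_0+\Sigma)+g\ge0,\qquad \phi^s=A\de(w_0+z-\nu/6),
\]
such that
\begin{equation}\label{prof}
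\|z\|_{\CX^5}+|J|\le C\de,\qquad \|\Sigma\|_{\CX^4}\le C\de^4,\qquad \|g\|_{H^3_+(\cosh x)}\le C\de^3 .
\end{equation}
It has all the properties stated in Theorem \ref{main}{\rm(i)}.
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Reformulation.} We require $P(\xi_1g)=0$, and write $w=w_0+z$, $\phi=A\de(w-\nu/6)$, $\CM=\CM(\phi,S_0+\Sigma)$. We have $\xi_1\CM'-\phi'\pa_{\xi_1}\CM=\phi'b+\Sigma'\xi_1\CM_S$. By \eqref{ids}, the microscopic part and the five moments of the kinetic equation are equivalent to
\begin{align}
\CT g&=-\phi'b-\Sigma'P^\perp(\xi_1\CM_S)+\ve^{-1}Q\big(2(\CM-\mu)+g,g\big),\label{f1}\\
\Sigma'&=\phi'\rho[g]/(R\Theta).\label{f2}
\end{align}
The Poisson equation is $-\de^2\phi''+W(\phi,S_0+\Sigma)=\rho[g]$. By \eqref{visc} and Lemma \ref{cubic} it becomes
\begin{equation}\label{f3}
\begin{split}
\CL z+J(1+w_0)={}&-\big[N(w)-N(w_0)-N'(w_0)z\big]-Jz-\de\tilde r\\
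&+\frac{\rho[g-\ve\phi'g_0]-W(\phi,S_0+\Sigma)+W(\phi,S_0)}{A\de^3}.
\end{split}
\end{equation}

\textbf{Step 2.} \emph{Fixed point.} Consider the convex set
\[
\|z\|_{\CX^5}+|J|\le\de^{1/2},\qquad \|\Sigma\|_{\CX^4}\le\de^{15/4},\qquad \|g\|_{H^3_+(\cosh x)}\le\de^{11/4}.
\]
Given a point of it, the right side of \eqref{f1} is microscopic. Let $\hat g$ be the solution given by Lemma \ref{steady}. Then define $\hat\Sigma$ and $(\hat z,\hat J)$ by solving \eqref{f2} and \eqref{f3}, with $\hat g$ in place of $g$ on the right.

Note that $\CT(\ve\phi'g_0)=-\phi'b_0+\ve\phi''\xi_1g_0-\ve(\phi')^2P^\perp\pa_{\xi_1}g_0$, and that $\phi'$, $b-b_0$ and $\CM-\mu$ are $O(\de)$. Lemma \ref{steady} and \eqref{Qest} give, in $H^3_+(\cosh x)$,
\begin{equation}\label{ghat}
\|\hat g-\ve\phi'g_0\|\le C\de^4+C\de\|g\|,\qquad \|\hat g\|\le C\de^3 .
\end{equation}
It follows that $\|\hat\Sigma\|_{\CX^4}\le C\de^4$ and
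\[
\|\hat z\|_{\CX^5}+|\hat J|\le C(\|z\|_{\CX^5}+|J|)^2+C\de+C\de^{-2}\|g\|+C\de^{-3}\|\Sigma\|_{\CX^4}\le C\de^{3/4}.
\]
So the set is mapped into itself.

The set is compact and metrizable in the weak topology. Along a weakly convergent sequence the coefficients converge locally uniformly, and $g$ converges strongly in $L^2_{\rm loc}(dx;|\cdot|_0)$. We may therefore pass to the limit in the three linear problems, and their uniqueness shows that the map is weakly continuous. The Schauder-Tychonoff theorem gives a fixed point. Inserting it in the estimates above yields \eqref{prof}.

\textbf{Step 3.} \emph{End states.} By \eqref{prof} the limits $[M_\pm,\phi_\pm]$ are attained at the rate $e^{-|x|}$, and they are quasineutral. The quantities
\[
\int\xi_1F^s\,d\xi,\qquad \int\xi_1^2F^s\,d\xi+p_e(\phi^s)-\tfrac12\de^2(\pa_x\phi^s)^2,\qquad \int\xi_1\big(\tfrac12|\xi|^2+\phi^s\big)F^s\,d\xi
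\]
are constant in $x$. This gives the Rankine-Hugoniot conditions. By \eqref{f2} and \eqref{ghat},
\[
S_+-S_-=\nu A^2\theta_0^{-1}\de^4\int(w_0')^2dx+O(\de^5)>0 .
\]
At the end states,
\[
\rho_e'(\phi_\pm)-\frac{\rho_\pm}{u_\pm^2-\frac53\theta_\pm}=W_\phi=\de^2\big(4\mp2\nu+O(\de)\big)>0 .
\]
By \eqref{Pvv}, this is \eqref{under}.

\textbf{Step 4.} \emph{Positivity.} Write $F^s=F_p-F_n$, with $F_p$ and $F_n$ the positive and negative parts. Then $F_n\le|g|$. By Sobolev embedding, $F_n=0$ for $|\xi|\le R_\de$, where $R_\de\to\infty$ as $\de\to0$. On the set where $F^s<0$,
\[
\ve\big(\xi_1\pa_x-\pa_x\phi^s\pa_{\xi_1}\big)F_n+\Upsilon[F^s]F_n=-Q^+(F^s,F^s)\le2Q^+(F_p,F_n).
\]
We have $\Upsilon[F^s]\ge c\lag\xi\rag$ and $|F_p-\mu|_+\le|F^s-\mu|_+\le C\de$. Multiply by $F_n/\mu$, integrate, and use \eqref{Qest} and \eqref{coer}. We obtain
\[
c\|F_n\|_{L^2_+}^2\le C\de\|F_n\|^2_{L^2_+}+C\|F_n\|^2_{L^2}\le C(\de+R_\de^{-1})\|F_n\|^2_{L^2_+}.
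\]
Hence $F_n=0$.
\end{proof}

\section{The a priori estimates}
For a shift $X(t)$ with $X(0)=0$, put
\[
f(t,x,\xi)=F(t,x+X(t),\xi)-F^s(x,\xi),\qquad \vp(t,x)=\phi(t,x+X(t))-\phi^s(x).
\]
With $\CB=\xi_1\pa_x-\pa_x\phi^s\pa_{\xi_1}-2\ve^{-1}Q(F^s,\cdot)$, the equations are
\begin{equation}\label{pert}
\left\{\begin{aligned}
&\pa_tf+\CB f=\vp'\pa_{\xi_1}(F^s+f)+\dot X\pa_x(F^s+f)+\ve^{-1}Q(f,f),\\
&-\de^2\vp''+\rho_e(\phi^s+\vp)-\rho_e(\phi^s)=\rho[f].
\end{aligned}\right.
\end{equation}
Let $\CK=-\de^2\pa_x^2+\rho_e'(\phi^s)$ and $\Phi f=\CK^{-1}\rho[f]$. Fix a real $\chi_0\in C_c^\infty(\R)$ with $\int\chi_0w_0'=1$, and set
\[
\ell(z)=\int\chi_0z\,dx,\qquad c_1=\int n_0m_0\,d\xi=\kappa+\theta_0|m_0|_0^2>0,\qquad K=u_0/c_1 .
\]
We define the shift by
\begin{equation}\label{shift}
\dot X=-K\de A^{-1}\ell(\Phi f).
\end{equation}
The linear part of \eqref{pert}, \eqref{shift} is then $\pa_tf=\CA f$, where
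\[
\CA f=-\CB f+(\Phi f)'\pa_{\xi_1}F^s-K\de A^{-1}\ell(\Phi f)\,\pa_xF^s .
\]

\subsection{Estimates on the linearized system}
In this subsection \emph{all norms carry the weight $e^{-\al x}$}. We write $\|\cdot\|$, $\|\cdot\|_\pm$ and $\|\cdot\|_{H^k}$ for them, and $a=e^{-2\al x}$. Functions are complex valued. The operator $\CI=\int_{-\infty}^x$ is the inverse of $\pa_x$, and maps $H^k$ boundedly to $H^{k+1}$. Let $\sigma_0=\al(2-\nu)/2\le\frac14$.

\begin{lemma}\label{scalar}
If $\re\widetilde\La\ge-\sigma_0$ and $z\in H^4$, then
\[
\|z\|\le C\big\|\widetilde\La z+\pa_x\CL z+\ell(z)w_0'\big\| .
\]
\end{lemma}

\begin{proof}
Let $r$ be the function on the right and $q=\sD z$. Using \eqref{fact} and $w_0'=1-w_0^2$, we compute
\[
\sD\pa_x\widetilde\sD=-\pa_x^3+4\pa_x-\nu(\pa_x^2+2w_0\pa_x).
\]
Since $\sD w_0'=0$, we have $(\widetilde\La+\sD\pa_x\widetilde\sD)q=\sD r$. Multiplying by $a\bar q$ gives
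\begin{multline*}
\re\widetilde\La\,\|q\|^2+(3\al+\nu)\|q'\|^2+\int a\big(4\al-4\al^3-2\nu\al^2-2\nu\al w_0+\nu w_0'\big)|q|^2dx\\
\le C\|r\|\,\|q\|_{H^1}.
\end{multline*}
For $\al=(2-\nu)/8$ the bracket is at least $2\sigma_0$. So $\|q\|_{H^1}\le C\|r\|$.

Write $z=\ell(z)w_0'+z_1$, so that $\sD z_1=q$ and $\ell(z_1)=0$. The formula for $z$ in Lemma \ref{ode} gives $\|z_1\|\le C\|q\|$, because $\al<2$. Applying $\ell$ to the equation gives $(\widetilde\La+1)\ell(z)=\ell(r)-\ell(\pa_x\CL z_1)$. Hence $|\ell(z)|\le C\|r\|$.
\end{proof}

Let $\mathscr D$ be the space of $f\in L^2_+$ with $(\xi_1\pa_x-\pa_x\phi^s\pa_{\xi_1})f\in L^2_-$.

\begin{proposition}\label{res}
If $\re\La\ge-K\sigma_0\de^2$ and $f\in\mathscr D$, then
\[
\|f\|_+\le C\de^{-3}\|(\La-\CA)f\|_- .
\]
\end{proposition}

\begin{proof}
\textbf{Step 1.} \emph{Subtracting the steady response.} Let $M=\CM(\phi^s,S_0)$, with velocity $u(x)$ and temperature $\theta(x)$, and evaluate $m,b,n$ at $(\phi^s,S_0)$. By \eqref{prof}, $G=F^s-M$ and its derivatives of order at most two are $O(\de^3)$ in $|\cdot|_+$, uniformly in $x$.

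Let $L_M=-2Q(M,\cdot)$. We write $f=P_Mf+f^\perp$, where $P_Mf\in\ker L_M$ and $f^\perp$ is microscopic. Then $|P_Mf-Pf|_+\le C\de|Pf|_0$. In this proof, put
\begin{gather*}
h=(\La-\CA)f,\qquad \vp=\Phi f,\qquad f_1=f-\vp m,\\
\Xi=\|\vp\|+\de^{-3}\|h\|_-,\qquad \CN^2=\|Pf_1\|^2+\ve^{-1}\|f_1^\perp\|_+^2+\de^2\|\vp'\|^2 .
\end{gather*}
Note that $\|f_1\|_+\le C\CN$.

We have $L_Mm=0$, $\xi_1m'-\pa_x\phi^s\pa_{\xi_1}m=b'$, and $\pa_xF^s=A\de w_0'm_0+O(\de^2)$. Therefore
\begin{equation}\label{E}
\La f+K\de^2\ell(\vp)w_0'm_0+\CB f_1+\vp'b=r_1+r_2 .
\end{equation}
Here $r_1=-\vp b'+2\ve^{-1}\vp\,Q(G,m)$ is microscopic, and $r_2$ collects $h$, $\vp'\pa_{\xi_1}G$ and the rest of the shift term. They satisfy
\[
\|r_1\|_-\le C\de\,\Xi,\qquad \|r_2\|_-\le C\de^3(\|\vp'\|+\Xi).
\]
Since $\rho[m]=R_\phi$, Lemma \ref{cubic} turns the Poisson equation into
\begin{equation}\label{Poi}
\rho[f_1]=\de^2\big(-\vp''+N'(w_0)\vp+O(\de)\vp\big).
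\end{equation}

\textbf{Step 2.} \emph{Energy estimate.} We claim that
\begin{equation}\label{claim}
\CN\le C\de\,\Xi .
\end{equation}
Let $\chi\in C_c^\infty(\R^3;[0,1])$ equal $1$ on the unit ball, and introduce the weight
\[
\Omega=\mu^{-1}(\mu/M)^{\chi(\de^{1/4}\xi)} .
\]
Then $|\mu\Omega-1|+|\pa_x\ln\Omega|\le C\de^{1/2}$ and $|\pa_{\xi_1}\ln\Omega|\le C\lag\xi\rag$.

For a polynomial $p(\xi)$, the function $p(M\Omega-1)$ vanishes for $|\xi|\le\de^{-1/4}$ and is bounded by $C|p|e^{C\de|\xi|^2}$. So it is $O(\de^{10})$ in $L^2(\lag\xi\rag^4\mu\,d\xi)$, and so are its first derivatives. We may therefore replace $\Omega$ by $1/M$ whenever it multiplies $pM$. In particular, by \eqref{Qest} and \eqref{coer},
\begin{equation}\label{locco}
\re\int\Omega\,\bar f_1L_Mf_1\,d\xi\ge c|f_1^\perp|_+^2-C\de^{10}|f_1|_+^2 .
\end{equation}

Multiply \eqref{E} by $a(\theta\Omega\bar f+\bar\vp)$, integrate, and take the real part. Up to the error just described, the multiplier equals $a(\theta\Omega\bar f_1+\bar\vp n)$. We write $\mathcal O$ for any term bounded by
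\[
C\big(\de^{1/2}\CN^2+\de\,\Xi\CN+\de^2\Xi^2\big).
\]
The shift term and $r_2$ contribute $\mathcal O$. So does $r_1$, which is orthogonal to $n$. Four terms remain.

(a) \emph{$\CB f_1$ against $\theta\Omega\bar f_1$.} Integrate by parts, and use \eqref{locco} and $\ve^{-1}G=O(\de)$. This term is at least
\[
\al\int a\,\mathcal F(f_1)\,dx+c\ve^{-1}\|f_1^\perp\|_+^2-\mathcal O .
\]

(b) \emph{$\CB f_1$ against $\bar\vp n$.} The collision terms vanish, and $\pa_xn$ and $\pa_x\phi^s$ are $O(\de)$. By \eqref{xin} this term equals
\[
-\re\int(a\bar\vp)'\big(u\,\rho[f_1]+\theta\,\mathsf b\big)dx+\mathcal O,\qquad
\mathsf b=\int\frac bMf_1\,d\xi=\int\frac bMf_1^\perp\,d\xi .
\]
We have $\|\mathsf b\|\le C\de\CN$. Inserting \eqref{Poi} and integrating by parts, we get
\[
3\al u_0\de^2\|\vp'\|^2-\re\int a\theta\,\bar\vp'\mathsf b\,dx+\mathcal O .
\]

(c) \emph{The term $\vp'b$.} Since $b$ is microscopic, it gives $\re\int a\theta\vp'\bar{\mathsf b}\,dx+\mathcal O$. This cancels the middle term in (b).

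(d) \emph{The term $\La f$.} Here we use the exact multiplier. Since $\rho[f]=\CK\vp$, we obtain
\[
\re\La\cdot\mathsf E+2\al\de^2\re\int a\,\La\vp\,\bar\vp'\,dx,
\]
where
\[
\mathsf E=\iint a\theta\Omega|f|^2+\int a\Big(\de^2|\vp'|^2+\big(\rho_e'(\phi^s)-4\al^2\de^2\big)|\vp|^2\Big).
\]
As $0\le\mathsf E\le C(\CN^2+\Xi^2)$, we have $\re\La\cdot\mathsf E\ge-\mathcal O$.

To eliminate $\La\vp$, integrate \eqref{E} in $\xi$. The mass flux of $f_1$ is $u_0\rho[f_1]+\su_1$, with $\su$ the coefficient in $Pf_1$. By \eqref{Poi},
\[
\de\La\vp=u_0\CK^{-1}\de^2\pa_x^2(\de\vp')-\CK^{-1}\de\pa_x\su_1+O\big(\de^2\Xi+\de^3\CN\big)\quad\text{in }L^2 .
\]
Comparison with the Fourier multiplier $\kappa-\de^2(ik+\al)^2$ gives the operator bounds
\[
\|\CK^{-1}\de^2\pa_x^2\|\le1+C\de,\qquad \|\CK^{-1}\de\pa_x\|\le\frac1{2\sqrt\kappa}+C\de .
\]
With $y=\de\|\vp'\|$, the term (d) is thus at least $-2\al u_0y^2-\al\kappa^{-1/2}\|\su_1\|y-\mathcal O$.

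Adding (a)--(d), we find
\[
\al\Big(\int a\mathcal F(f_1)\,dx+u_0y^2-\kappa^{-1/2}\|\su_1\|y\Big)+c\ve^{-1}\|f_1^\perp\|_+^2\le\mathcal O .
\]
By \eqref{super}, $\kappa^{-1/2}\|\su_1\|y\le\frac12\int a\mathcal F(f_1)+\frac12u_0y^2$. So $c\CN^2\le\mathcal O$, which proves \eqref{claim}. Explicitly,
\begin{equation}\label{gain}
\|\vp\|_{H^1}\le C\Xi,\qquad \|f_1\|_+\le C\de\,\Xi,\qquad \|f_1^\perp\|_+\le C\de^2\Xi .
\end{equation}

\textbf{Step 3.} \emph{The scalar equation.} Let $\psi_1=1$, $\psi_2=\xi_1$ and $\psi_3=\frac12|\xi|^2+\phi^s$. Then
\[
\int\psi_i\CB f_1\,d\xi=\pa_x\int\xi_1\psi_if_1\,d\xi\qquad(i=1,3).
\]
For $i=2$ there is the extra term $\pa_x\phi^s\rho[f_1]$, which is $O(\de^3\Xi)$ in $H^{-1}$ by \eqref{Poi}. We test \eqref{E} with $\psi_i$ and apply $\CI$:
\[
\int\xi_1\psi_if_1\,d\xi=-\CI\int\psi_i\big(\La f+K\de^2\ell(\vp)w_0'm_0\big)d\xi+O(\de^3\Xi)\quad\text{in }L^2 .
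\]
Write $n=\sum n_i(x)\psi_i$. The coefficients $n_i$ are constant up to $O(\de)$. Since $Kc_1=u_0$, it follows that
\begin{equation}\label{macro}
\int\xi_1nf_1\,d\xi=-\La\sum_in_i\,\CI\!\int\psi_if\,d\xi-u_0\de^2\ell(\vp)\CI w_0'+O(\de^3\Xi).
\end{equation}

Next we take the product $\lag\cdot,g_0\rag$ of \eqref{E}. We have
\[
\lag L_Mf_1,g_0\rag=-\lag f_1^\perp,b_0\rag+O(\de)|f_1^\perp|_+,\qquad \lag b,g_0\rag=-\fm+O(\de).
\]
Together with \eqref{gain}, this gives
\begin{equation}\label{micro}
\lag f_1^\perp,b_0\rag=\ve\La\lag f,g_0\rag-\ve\fm\vp'+O(\de^3\Xi)\quad\text{in }H^{-1}.
\end{equation}
By \eqref{xin} and \eqref{gain},
\[
u\,\rho[f_1]=\int\xi_1nf_1\,d\xi-\theta_0\lag f_1^\perp,b_0\rag+O(\de^3\Xi).
\]
We insert \eqref{Poi}, \eqref{macro} and \eqref{micro}, and use \eqref{visc}. The result is
\[
\La Y+u_0\de^2\big(\CL\vp+\ell(\vp)\CI w_0'\big)=O(\de^3\Xi)\quad\text{in }H^{-1},
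\]
where
\[
Y=\sum_in_i\,\CI\!\int\psi_if\,d\xi+\theta_0\ve\lag f,g_0\rag .
\]
Because $f=\vp m+f_1$, we have $\|Y-c_1\CI\vp\|\le C\de\Xi$. Set $Z=Y'/c_1$ and $\La=K\de^2\widetilde\La$. Then
\begin{equation}\label{red}
\big\|\widetilde\La Z+\pa_x\CL\vp+\ell(\vp)w_0'\big\|_{H^{-2}}+\|Z-\vp\|_{H^{-1}}\le C\de\,\Xi .
\end{equation}
None of the error terms contains $\La$.

\textbf{Step 4.} \emph{Conclusion.} Let $\mathcal J$ be a compactly supported mollifier at scale $\tau\in(0,1)$. We have the operator bounds
\[
\|\mathcal J\|_{H^{s}\to H^{s+k}}\le C\tau^{-k},\qquad \|\mathcal J-I\|_{H^1\to L^2}+\|[\mathcal J,N'(w_0)]\|_{H^1\to H^1}\le C\tau .
\]
For $z=\mathcal JZ$, \eqref{gain} and \eqref{red} therefore give
\[
\big\|\widetilde\La z+\pa_x\CL z+\ell(z)w_0'\big\|+\|z-\vp\|\le C(\tau+\de\tau^{-4})\Xi .
\]
Choose $\tau=\de^{1/5}$. Lemma \ref{scalar} yields $\|\vp\|\le C\de^{1/5}\Xi$, so $\Xi\le2\de^{-3}\|h\|_-$ for small $\de$. Finally $\|f\|_+\le C\Xi$ by \eqref{gain}.
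\end{proof}

\begin{corollary}\label{time}
Let $0<\sigma\le K\sigma_0\de^2$. Suppose that $f\in L^2(0,T;L^2_+)$ solves $\pa_tf=\CA f+h$ with $f(0)=0$. Then
\[
\int_0^Te^{2\sigma t}\|f\|_+^2\,dt\le C_\de\int_0^Te^{2\sigma t}\|h\|_-^2\,dt .
\]
\end{corollary}

\begin{proof}
By \eqref{Qest} and \eqref{coer},
\begin{equation}\label{gard}
-\re\int a\lag\CA f,f\rag\,dx\ge c\|f\|_+^2-C_\de\|f\|^2 .
\end{equation}
For large real $\La$, the operator $\La-\CA:\mathscr D\to L^2_-$ is therefore coercive. It is onto by the method of continuity, starting from $\La+\xi_1\pa_x-\pa_x\phi^s\pa_{\xi_1}+\ve^{-1}\lag\xi\rag$, as in the proof of Lemma \ref{steady}. By Proposition \ref{res} and connectedness, it is bijective for all $\re\La\ge-\sigma$. Its inverse $L^2_-\to L^2_+$ is holomorphic in $\La$ and uniformly bounded.

Extend $h$ by zero outside $[0,T]$. By the Paley-Wiener and Plancherel theorems, $(\La-\CA)^{-1}\hat h(\La)$ is the Laplace transform of a solution that vanishes for $t<0$ and satisfies the stated bound. By \eqref{gard} and Gronwall's inequality, this solution equals $f$ on $[0,T]$.
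\end{proof}

\subsection{Energy estimates with derivatives}
From now on weights are written explicitly and $\de$ is fixed. Let $F\ge0$ be a solution on $[0,T]$ such that $f\in C_tH^1(\varpi)\cap L^2_tH^1_+(\varpi)$ for both $\varpi=1$ and $\varpi=e^{-\al x}$. We make the a priori assumption
\begin{equation}\label{aps}
\sup_{0\le t\le T}\|f(t)\|_{H^1}\le\eta_1,\qquad E_0\le\eta_1,
\end{equation}
where $\eta_1$ is small depending on $\de$.

The Poisson equation in \eqref{pert} has the form $-\de^2\vp''+(\kappa+O(\de))\vp=\rho[f]$. Hence, for both weights,
\begin{equation}\label{ell}
\begin{gathered}
\|\vp\|_{H^2(\varpi)}+|\dot X|+\eta_1^{-1}\|\vp-\Phi f\|_{H^2(\varpi)}\le C_\de\|Pf\|_{L^2(\varpi)},\\
\|\vp\|_{W^{2,\infty}}\le C_\de\eta_1 .
\end{gathered}
\end{equation}

\begin{lemma}\label{damp}
For $\varpi=1$ and for $\varpi=e^{-\al x}$ there is a functional $\mathcal E_\varpi$, equivalent to $\|f\|^2_{H^1(\varpi)}$, such that
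\[
\frac d{dt}\mathcal E_\varpi+c_\de\|f\|^2_{H^1_+(\varpi)}\le C_\de\|Pf\|^2_{L^2(\varpi)} .
\]
\end{lemma}

\begin{proof}
In the variables $t=\ve\tau$, $x=\ve y$,
\begin{equation}\label{resc}
\begin{split}
\pa_\tau f+\xi_1\pa_yf+Lf={}&\dot X\pa_yf+\pa_y(\phi^s+\vp)\pa_{\xi_1}f+Q\big(2(F^s-\mu)+f,f\big)\\
&+\pa_y\vp\,\pa_{\xi_1}F^s+\dot X\pa_yF^s .
\end{split}
\end{equation}
First suppose that $\varpi=1$ and that the right side is zero. The commutator $[\pa_{\xi_i},L]f=-2Q(\pa_{\xi_i}\mu,f)$ is microscopic. With norms and inner products in $L^2$, \eqref{Qest} and \eqref{coer} give
\begin{align*}
\tfrac d{d\tau}\|f\|^2+c\|f\|_+^2&\le C\|Pf\|^2,\\
\tfrac d{d\tau}\|\pa_yf\|^2+c\|P^\perp\pa_yf\|_+^2&\le0,\\
\tfrac d{d\tau}(\pa_yf,\pa_{\xi_1}f)+\|\pa_yf\|^2&\le C\|P^\perp\pa_yf\|_+\big(\|\nabla_\xi f\|_++\|f\|_+\big),\\
\tfrac d{d\tau}\|\nabla_\xi f\|^2+c\|\nabla_\xi f\|_+^2&\le C\|\pa_yf\|^2+C\|f\|_+^2 .
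\end{align*}
Add these inequalities with the factors $K_0,K_1,K_2,1$, where $K_2\gg1$, $K_1\gg K_2^2$ and $K_0\gg K_1$. This gives a functional equivalent to $\|f\|^2+\|\pa_yf\|^2+\|\nabla_\xi f\|^2$, with dissipation
\[
\mathscr R=\|f\|_+^2+\|\pa_yf\|_+^2+\|\nabla_\xi f\|_+^2 .
\]
All constants so far are independent of $\de$.

Now insert the weight and restore the right side of \eqref{resc}. The weight contributes $O(\ve)\mathscr R$. The first two terms on the right commute with $\pa_y$ and $\nabla_\xi$ up to small first-order terms, and they are skew-symmetric up to a small multiple of $\lag\xi\rag$. By \eqref{ell} they contribute $O(\de+C_\de\eta_1)\mathscr R$. So does the collision term, by \eqref{Qest} and the embedding $H^1(\R)\subset L^\infty(\R)$. These errors are absorbed. By \eqref{prof} and \eqref{ell}, the last two terms have $H^1(\varpi)$ norm at most $C_\de\|Pf\|_{L^2(\varpi)}$.
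\end{proof}

\begin{proposition}\label{decay}
Under \eqref{aps} there is $\sigma>0$, independent of $T$, such that
\[
\|f(t)\|_{H^1(e^{-\al x})}+|\dot X(t)|\le C_\de E_0e^{-\sigma t}.
\]
\end{proposition}

\begin{proof}
Take $\varpi=e^{-\al x}$. We have $\pa_tf=\CA f+h$ with
\[
h=\dot Xf'+\vp'\pa_{\xi_1}f+\ve^{-1}Q(f,f)+(\vp-\Phi f)'\pa_{\xi_1}F^s .
\]
By \eqref{ell} and \eqref{Qest}, $\|h\|_{L^2_-(\varpi)}\le C_\de\eta_1\|f\|_{H^1_+(\varpi)}$. Put $I=\int_0^Te^{2\sigma t}\|f\|^2_{H^1_+(\varpi)}dt$.

Lemma \ref{damp} gives $\mathcal E_\varpi(t)\le C_\de E_0^2$ for $t\le1$. Apply Corollary \ref{time} to $\min(t,1)f$ to obtain
\[
\int_0^Te^{2\sigma t}\|f\|^2_{L^2(\varpi)}\,dt\le C_\de E_0^2+C_\de\eta_1^2I .
\]
For small $\sigma$, Lemma \ref{damp} then yields
\[
e^{2\sigma T}\mathcal E_\varpi(T)+\tfrac12c_\de I\le C_\de E_0^2+C_\de\eta_1^2I .
\]
The last term is absorbed. The same argument applies with $T$ replaced by any earlier time, and \eqref{ell} bounds $\dot X$.
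\end{proof}

\subsection{Entropy estimate}
Let $\mathcal D(F)=-\int Q(F,F)\ln F\,d\xi\ge0$ be the entropy dissipation, understood in its usual symmetrized form. Assuming $E_0>0$, put $\varsigma=\sigma/(2\al)$ and $e^{-x_0}=E_0^{1/2}$.

\begin{proposition}\label{entropy}
Under \eqref{aps},
\[
\sup_{0\le t\le T}\|f(t)\|_{H^1}^2+\int_0^T\!\!\int_{x\ge x_0+\varsigma t+1}\mathcal D(F)\,dxdt\le C_\de E_0^{3/4}.
\]
\end{proposition}

\begin{proof}
We use the unshifted variables. Note that $|X(t)|\le C_\de E_0$ by Proposition \ref{decay}. Let
\[
\mathsf h=F\ln\frac F{M_+}-F+M_+,\qquad \Pi=\int_{\phi_+}^\phi(s-\phi_+)\rho_e'(s)\,ds+\frac{\de^2}2(\pa_x\phi)^2,
\]
and $\tilde\jmath=\int(\xi_1-u_+)F\,d\xi$, $D_t=\pa_t+u_+\pa_x$. The $H$-theorem gives
\[
\pa_t\int\mathsf h\,d\xi+\pa_x\int\xi_1\mathsf h\,d\xi+\ve^{-1}\mathcal D(F)\le-\theta_+^{-1}\tilde\jmath\,\pa_x\phi .
\]
(Where $F$ vanishes, use $\ln(F+\eta M_+)$, let $\eta\to0$ and apply Fatou's lemma.) By $D_t\rho[F]+\pa_x\tilde\jmath=0$ and the Poisson equation,
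\[
\tilde\jmath\,\pa_x\phi=D_t\Pi+\pa_x\big[(\phi-\phi_+)(\tilde\jmath-\de^2D_t\pa_x\phi)\big].
\]
Hence
\begin{equation}\label{Hth}
\pa_t\mathcal H+\pa_x\mathcal Q+\theta_+\ve^{-1}\mathcal D(F)\le0,
\end{equation}
where
\[
\mathcal H=\theta_+\int\mathsf h\,d\xi+\Pi,\qquad
\mathcal Q=\theta_+\int\xi_1\mathsf h\,d\xi+u_+\Pi+(\phi-\phi_+)(\tilde\jmath-\de^2D_t\pa_x\phi).
\]

We have $0\le\mathsf h\le C|F-M_+|^{3/2}M_+^{-1/2}$. By H\"older's inequality,
\begin{equation}\label{hup}
\int\lag\xi\rag\mathsf h\,d\xi\le C|F-M_+|_0^{3/2}.
\end{equation}
The Maxwellian with the same moments as $F$ minimizes the entropy, and these moments are close to those of $M_+$. Therefore
\begin{equation}\label{hlow}
\int\mathsf h\,d\xi\ge c|P(F-M_+)|_0^2 .
\end{equation}
Moreover $(\rho_e'(\phi)-\de^2\pa_x^2)\pa_t\phi=-\pa_x\big(\int\xi_1F\,d\xi-j\big)$. So $\|\pa_t\phi\|_{H^1(\varpi)}\le C_\de\|Pf\|_{L^2(\varpi)}$ for both weights.

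Let $I_t=[x_0+\varsigma t,\,x_0+\varsigma t+1]$. By Propositions \ref{profile} and \ref{decay},
\begin{multline*}
\|F-M_+\|_{L^2(I_t)}+\|\phi-\phi_+\|_{H^2(I_t)}+\|\pa_t\phi\|_{H^1(I_t)}\\
\le C_\de\big(E_0e^{\al x_0-\sigma t/2}+e^{-x_0-\varsigma t}\big)\le C_\de E_0^{1/2}e^{-\sigma t/2}.
\end{multline*}
With \eqref{hup}, this gives $\int_0^T\!\int_{I_t}(\mathcal H+|\mathcal Q|)\le C_\de E_0^{3/4}$. The initial perturbation decays like $e^{-\al x}$ in $L^2$, so \eqref{hup} also gives $\int_{x\ge x_0}\mathcal H(0)\le C_\de E_0^{3/4}$.

Integrate \eqref{Hth} against a cutoff that rises from $0$ to $1$ across $I_t$. There is no flux at $+\infty$, again by \eqref{hup}. We obtain the bound on $\mathcal D(F)$ and, by \eqref{hlow},
\[
\int_{x\ge x_0+\varsigma t+1}|P(F-M_+)|_0^2\,dx\le C_\de E_0^{3/4}.
\]
On this region, $F^s(\cdot-X(t))-M_+$ has $L^2$ norm $O(E_0^{1/2})$. On its complement, Proposition \ref{decay} bounds the $L^2$ norm of $f$ by $C_\de E_0^{1/2}$. Thus $\|Pf(t)\|_{L^2}^2\le C_\de E_0^{3/4}$ on $[0,T]$. Lemma \ref{damp} with $\varpi=1$ and Gronwall's inequality finish the proof.
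\end{proof}

\section{Local existence}

\begin{lemma}\label{local}
There are $\eta_2,T_2>0$, depending on $\de$, with the following property. If $F_0\ge0$ and $\|F_0-F^s\|_{H^1}\le\eta_2$, then \eqref{VPB} has a unique solution $F\ge0$ with $F-F^s\in C([0,T_2];H^1)\cap L^2(0,T_2;H^1_+)$. If also $F_0-F^s\in H^1(e^{-\al x})$, the same regularity holds with the weight $e^{-\al x}$.
\end{lemma}

\begin{proof}
We use the standard positivity-preserving iteration; compare \cite{G} and \cite[Section 4]{DL}. Let $F^k=F^s+f^k$ with $f^0=0$, and let $\phi^k=\phi^s+\vp^k$ be its potential. Solve
\begin{multline*}
\big(\pa_t+\xi_1\pa_x-\pa_x\phi^k\pa_{\xi_1}+\ve^{-1}\Upsilon[F^k]\big)f^{k+1}\\
=\pa_x\vp^k\pa_{\xi_1}F^s+\ve^{-1}\big(Q^+(2F^s+f^k,f^k)-\Upsilon[f^k]F^s\big)
\end{multline*}
along characteristics, with $F^{k+1}(0)=F_0$. The source term for $F^{k+1}$ is $\ve^{-1}Q^+(F^k,F^k)$, so $F^{k+1}\ge0$.

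Give the $\xi$-derivatives a small weight $\gamma_1$ in the squared $H^1$ norms, and let
\[
Y_k=\sup_{t\le T_2}\|f^k\|^2_{H^1}+\ve^{-1}\int_0^{T_2}\|f^k\|^2_{H^1_+}\,dt .
\]
We have $\Upsilon[F^k]\ge c\lag\xi\rag$, and $f\mapsto2Q^+(\mu,f)-\Upsilon[f]\mu$ is bounded in $|\cdot|_0$. For small $Y_k$ and $T_2$, the energy estimate and \eqref{Qest} give
\[
Y_{k+1}\le C\|F_0-F^s\|_{H^1}^2+\big(C\de+C\gamma_1+C_\de T_2+C_\de Y_k\big)Y_k .
\]
So the iterates stay small. Their differences satisfy the analogous inequality in $L^2$, with no initial term. This gives convergence and uniqueness. Continuity in time follows from the energy identity. The weighted norms obey the same estimate, with the unweighted $Y_k$ inside the bracket.
\end{proof}

\section{Global existence and large time behavior}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Proposition \ref{profile}. For part (ii) we may assume $E_0>0$. Start from the local solution. The right side of \eqref{shift} is Lipschitz in $X$, so it defines the shift.

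Take $\eta_1\le\eta_2$. If $\eta_0$ is small, Proposition \ref{entropy} improves \eqref{aps} to $\|f\|_{H^1}\le\eta_1/2$. Lemma \ref{local} holds around every translate of $F^s$, so the solution is global. By Proposition \ref{decay}, $X(t)$ has a limit $X_\infty$, and $|X(t)-X_\infty|\le C_\de E_0e^{-\sigma t}$. Propositions \ref{decay} and \ref{entropy} now give \eqref{bounds}.

It remains to prove \eqref{limit}. By the maximum principle, $\|\widetilde\phi\|_{L^\infty}\le C\|\rho[\widetilde F]\|_{L^\infty}$, so it suffices to treat $\widetilde F$. Suppose that
\begin{equation}\label{contra}
\int\lag\xi\rag^2|\widetilde F(t_k,x_k,\xi)|\,d\xi\ge\eta>0,\qquad t_k\to\infty .
\end{equation}
The weighted bound in \eqref{bounds} forces $x_k\ge\frac32\varsigma t_k$ for large $k$.

The translates $F(t_k+t,x_k+x,\xi)$, $|t|\le1$, are bounded in $L^\infty_tH^1_{\rm loc}$. Their time derivatives are locally bounded in $L^2$, and the weight $1/\mu$ controls their velocity tails. Hence a subsequence converges in $L^1(\lag\xi\rag^2d\xi)$, locally uniformly in $(t,x)$. The limit $F_\infty$ solves \eqref{VPB}, and $F_\infty-M_+$ is small in $L^\infty_tH^1$.

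By Proposition \ref{entropy} and Fatou's lemma, $\mathcal D(F_\infty)=0$. So $F_\infty$ is a local Maxwellian, with parameters $\rho$, $\mathbf u\in\R^3$ and $\theta$, and $Q(F_\infty,F_\infty)=0$. We compare the powers of $\xi-\mathbf u$ in the equation for $\ln F_\infty$.
\begin{itemize}
\item The cubic terms give $\pa_x\theta=0$, hence $\theta=\theta_+$.
\item The quadratic terms then give $\pa_x\mathbf u=0$, hence $\mathbf u=u_+e_1$.
\item The linear terms give $\rho=\rho_+e^{-(\phi_\infty-\phi_+)/\theta_+}$.
\end{itemize}
Multiplying the Poisson equation by $\phi_\infty-\phi_+$ and integrating, we get $\phi_\infty=\phi_+$. Thus $F_\infty=M_+$, which contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
By Theorem \ref{main}, $F(t)-M_-\mathbf 1_{x<0}-M_+\mathbf 1_{x>0}$ is bounded in $L^2$, uniformly in $t$. Rescaling $x$ gives the factor $\tau^{1/2}$. The limit satisfies the entropy inequality because $j(S_+-S_-)>0$. By \eqref{under} it violates Liu's condition.
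\end{proof}

\section{Appendix}
We use the following classical facts on the hard-sphere operator. From \cite{GPS} (see also \cite[Appendix]{DL}),
\begin{equation}\label{Qest}
|Q(f,g)|_-+|Q^+(f,g)|_-\le C\big(|f|_+|g|_0+|f|_0|g|_+\big).
\end{equation}
The operator $L$ is symmetric, and by \cite[Chapter 7]{CIP},
\begin{equation}\label{coer}
\lag Lf,f\rag\ge c|P^\perp f|_+^2,\qquad |Q^+(\mu,f)|_0\le C|f|_0 .
\end{equation}
Finally, $Q(f,g)$ is microscopic. By translation invariance, $Q$ and $Q^+$ obey the Leibniz rule in $\xi$.

\begin{proof}[Proof of Lemma \ref{steady}]
All norms carry the weight $\cosh x$. For $\tau\in[0,1]$ put
\[
L_\tau=(1-\tau)\lag\xi\rag+\tau L^\sharp,\qquad \CT_\tau=\xi_1\pa_x-\phi'\pa_{\xi_1}+\tau\phi'P\pa_{\xi_1}+\ve^{-1}L_\tau .
\]
These operators act on the Banach space of $g\in H^3_+$ with $(\xi_1\pa_x-\phi'\pa_{\xi_1})g\in H^3_-$. By \eqref{sharp}, $L_\tau$ is coercive uniformly in $\tau$. By the Leibniz rule and \eqref{Qest},
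\[
\big|[\pa_\xi^\beta,L_\tau]g\big|_-\le C\sum_{|\beta'|<|\beta|}|\pa_\xi^{\beta'}g|_+ .
\]

Apply $\pa_x^i\pa_\xi^\beta$ with $i+|\beta|\le3$, and pair with $\cosh^2x\,\pa_x^i\pa_\xi^\beta g$. After integration by parts, the first-order terms and their commutators are $O(\|g\|^2_{H^3_+})$. Hence
\[
\|\pa_x^i\pa_\xi^\beta g\|^2_{L^2_+}\le C\sum_{|\beta'|<|\beta|}\|\pa_x^i\pa_\xi^{\beta'}g\|^2_{L^2_+}+C\ve\|g\|_{H^3_+}\big(\|g\|_{H^3_+}+\|\CT_\tau g\|_{H^3_-}\big).
\]
Induction on $|\beta|$ gives $\|g\|_{H^3_+}\le C\ve\|\CT_\tau g\|_{H^3_-}$ for small $\ve$.

For $h\in C_c^\infty$, solve $\CT_0g=h$ along characteristics. Since $\frac12\xi_1^2+\phi$ is conserved, $g$ has compact support in $\xi$. The damping $\lag\xi\rag/\ve$ dominates the growth of the derivatives of the flow and of the weight, so $g\in H^3_+$. By density $\CT_0$ is onto, and by the method of continuity so is $\CT_1$.

If $\CT_1g=h$ and $Ph=0$, then $y=P(\xi_1g)\in L^2$ solves $y'+\gamma\ve^{-1}y=0$. So $y=0$ and $\CT g=\CT_1g$. This proves (b).

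The same argument without the variable $x$ shows that $L^\sharp$ is invertible, with estimates for all $\xi$-derivatives. Take $g_0=-(L^\sharp)^{-1}b_0$. Applying $P$ gives $P(\xi_1g_0)=0$, which proves (a).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
The first statement follows from Weyl's argument \cite{We}, which we recall. By \eqref{Pvv}, $p_e$ is convex as a function of $v$, and $\CP_{vv}>0$. Also $\CP_S>0$. Let two distinct states satisfy the Rankine-Hugoniot conditions with mass flux $j>0$. Then $v_+\ne v_-$.

Join them by the segment on which $\CP+j^2v$ is constant. On it the ion pressure $\CP-p_e$ is concave, hence positive, so the segment defines a function $S(v)$. The energy condition reads $\int_{v_-}^{v_+}\theta S'\,dv=0$. We have $\CP_SS'=-(j^2+\CP_v)$, and $\CP_SS''=-\CP_{vv}<0$ wherever $S'=0$. So $S'$ has exactly one zero, and it is interior. Thus $u^2-c_s^2=v^2(j^2+\CP_v)$ has opposite signs at the two states, and \eqref{under} is impossible.

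For the law \eqref{twoT}, put $y=y_0e^{(\zeta-1)\phi}$. Then $3(\rho_e')^2-\rho_e\rho_e''$ is a positive multiple of
\[
2-(\zeta^2-6\zeta+1)y+2\zeta^2y^2 .
\]
This is negative for some $y>0$ exactly when $\zeta^2-10\zeta+1>0$, that is, when $\zeta>5+2\sqrt6$.

In that case let $y_1$ be the smaller root, which is simple. Since $y$ decreases as $v$ increases, $\pa_v^2p_e=0<\pa_v^3p_e$ at $y=y_1$. For $y_0$ slightly larger than $y_1$, the number $\theta_0=-\frac9{40}\pa_v^2p_e(1)$ is small and positive. By \eqref{Pvv}, $\CP_{vv}=0$ at $\rho=1$, $\theta=\theta_0$. By continuity, $\CP_{vvv}>0$ there.
\end{proof}

\end{document}
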